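# Rigid fibers of Gelfand-Cetlin systems and non-abelian moment maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the heavy fibers of the Gelfand-Cetlin system on every co-adjoint orbit of $U(n)$. Their positions are the Smith normal forms of the corners of triangular Toeplitz matrices over a valued field. Conversely, every such matrix gives a stably non-displaceable fiber, whether or not that fiber is a torus. Both statements come from a theorem for an arbitrary compact connected group acting on a manifold of Fano type, which locates the superheavy level of the moment map by means of Seidel classes of families of loops. For the flag manifolds $\mathcal F(1,n-1;n)$ we prove that all other fibers are displaceable.

## 1. Introduction

The Hermitian matrices with a fixed spectrum $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$ form a co-adjoint orbit $\mathcal O_\lambda$ of $U(n)$, which is a partial flag manifold with a Kähler form. The eigenvalues of the leading principal submatrices make up the *Gelfand-Cetlin system* [GS]. Its values are triangular arrays $\mathbf u$, and they fill a polytope $\Delta_\lambda$. Cho, Kim and Oh [CKO1] proved that each fiber $L(\mathbf u)$ is an isotropic submanifold, and they found all the Lagrangian ones.

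The problem behind that work is to decide which fibers cannot be displaced by a Hamiltonian isotopy; see [Ki, Question 1.2]. Non-displaceability has been shown for a central torus [NNU], for $U(m)\subset \mathrm{Gr}(m,2m)$ [NU, EL], and along certain line segments for monotone full flag manifolds [CKO2] and monotone $\mathcal F(1,n-1;n)$ [Ki]. According to [Ki], complete answers are known only for projective spaces and for $\mathcal F(3)$ [Pa, CKO2]. In these works a non-torus fiber is accessible only when it is homogeneous or a limit of non-displaceable tori.

We show that rigidity is governed by linear algebra over a non-archimedean field $\Lambda$. An invertible $p\in\Lambda[z]/(z^n)$ acts on each $\Lambda[z]/(z^k)$ by a triangular Toeplitz matrix. The valuations of the invariant factors of these $n$ matrices form a triangular array $\mathbf u(p)$, which we call a *Toeplitz pattern*. Below, heaviness is meant in the sense of Entov and Polterovich [EP], and the coefficient field and the B-field are arbitrary.

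**Theorem A** (Corollary 5.2, Theorems 5.3 and 5.4). *Let $\lambda$ be arbitrary.*

1. *If $\mathbf u\in\Delta_\lambda$ is a Toeplitz pattern, then $L(\mathbf u)$ is stably non-displaceable.*
2. *For each primitive idempotent $e\in QH(\mathcal O_\lambda)$, exactly one fiber is $e$-heavy. It is $e$-superheavy, and it lies over a Toeplitz pattern given explicitly by the special Schubert classes.*
3. *If $\mathcal O_\lambda$ is a full flag manifold, then every Toeplitz pattern in $\Delta_\lambda$ occurs in (2).*

The proof computes no disc potentials. It rests on a result for a general compact connected Lie group $G$. To a dominant cocharacter $\nu$ one attaches a Bott-Samelson cycle of loops in $G$. Savelyev's extension [Sa] of the Seidel representation [Se] turns this cycle into a class $s_\nu$ in the quantum cohomology of a Hamiltonian $G$-manifold.

**Theorem B** (Theorem 4.2). *Let $M$ be a closed Hamiltonian $G$-manifold of Fano type with moment map $\mu$. Let $e$ be a primitive idempotent of $QH^{\mathrm{ev}}(M)$, with character $\chi$. Exactly one co-adjoint orbit $\mathcal O_\xi$ has an $e$-heavy preimage, and this preimage is $e$-superheavy. Its dominant representative $\xi$ is the shortest vector satisfying*
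$$\langle \xi,\nu\rangle\ \ge\ \log|\chi(s_\nu)|\qquad\text{for all dominant cocharacters }\nu .$$

Fano type (Definition 3.1) covers monotone manifolds, and co-adjoint orbits with arbitrary $\lambda$. No freeness or regularity is assumed. For a torus acting on a monotone manifold, Theorem B recovers the special fiber of [EP].

For $G=U(n)$ it says that $\xi$ is the Smith normal form of a Toeplitz matrix, that is, of an element of the dual group centralizing a principal nilpotent. This is a quantitative counterpart of the picture proposed by Teleman [Te]. The link between Toeplitz matrices and quantum cohomology is due to Peterson and Kostant [Ko]. Their totally positive tropicalization is studied in [Ri].

In some families we also prove the converse of Theorem A(1).

**Theorem C** (Theorem 6.3). *Let $\mathcal O_\lambda$ be $\mathcal F(1,n-1;n)$ with any $n\ge3$ and any $\lambda$, or $\mathrm{Gr}(2,n)$ with $4\le n\le 6$. Then $L(\mathbf u)$ is non-displaceable if and only if $\mathbf u$ is a Toeplitz pattern.*

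**Remark 1.1.** For general $\lambda$ we prove only that the remaining fibers are not heavy. Whether they are displaceable is left open. Bulk deformations of degree greater than two are not considered.

Section 2 introduces Toeplitz patterns and computes examples. Section 3 sets up the Floer theory and proves an excision lemma. Theorems B, A and C are proved in Sections 4, 5 and 6, in that order.

## 2. Gelfand-Cetlin systems and Toeplitz patterns

We identify $\mathfrak u(n)$ and its dual with the space $\mathcal H_n$ of Hermitian matrices, so that the pairing is $\operatorname{tr}(xy)$ and integral diagonal matrices generate loops of period one. Let $x^{(k)}$ be the leading $k\times k$ submatrix of $x$, with eigenvalues $u^{(k)}_1\ge\dots\ge u^{(k)}_k$. Put
$$\Phi(x)=\big(u^{(k)}_i\big)_{1\le i\le k\le n},\qquad L(\mathbf u)=\Phi^{-1}(\mathbf u).$$
Then $L(\mathbf u)\subset \mathcal O_\lambda$, where $\lambda=u^{(n)}$ is the top row. The smooth functions $\operatorname{tr}\big((x^{(k)})^j\big)$ Poisson commute [GS] and have the same joint fibers as $\Phi$.

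Throughout, $\Lambda$ is an algebraically closed field, complete for a surjective valuation $\operatorname{val}\colon\Lambda^\times\to\mathbb R$. We write $|t|=\exp(-\operatorname{val}t)$. The valuation ring is $\Lambda_0$ and its maximal ideal is $\Lambda_+$. The complex Novikov field is one example, and every field with a real valuation embeds in such a $\Lambda$.

**Definition 2.1.** Let $p\in\Lambda[z]/(z^n)$ be invertible, and let $T_k(p)$ be the matrix of multiplication by $p$ on $\Lambda[z]/(z^k)$. Write
$$T_k(p)\in GL_k(\Lambda_0)\operatorname{diag}(t_1,\dots,t_k)\,GL_k(\Lambda_0),\qquad \operatorname{val}t_1\ge\dots\ge \operatorname{val}t_k,$$
and set $u^{(k)}_i(p)=\operatorname{val}t_i$. An array of the form $\mathbf u(p)$, for some $\Lambda$ and $p$, is a *Toeplitz pattern*.

Multiplying $p$ by a unit of $\Lambda_0[z]/(z^n)$ does not change $\mathbf u(p)$. If $\|\cdot\|$ denotes the largest absolute value of a matrix entry, then
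$$u^{(k)}_1(p)+\dots+u^{(k)}_j(p)=\log\big\|\wedge^j T_k(p^{-1})\big\|. \tag{2.1}$$

**Example 2.2.** Let $p=y-z$ with $\operatorname{val}y=\delta>0$. The cokernel of $T_k(p)$ is $\Lambda_0/(y^k)$, so the $k$-th row is $(k\delta,0,\dots,0)$. The fiber is the Clifford torus in $\mathbb P^{n-1}$.

**Example 2.3.** Let $1\le w\le n-1$. Choose $y,\epsilon$ with $\operatorname{val}y=\operatorname{val}(y+\epsilon)=\delta>0$ and $\operatorname{val}\epsilon=w\delta$, and put
$$p=1+\frac{\epsilon}{y-z},\qquad p^{-1}=1-\frac{\epsilon}{y+\epsilon-z}.$$
By Example 2.2, each of $T_k(p^{\pm1})$ is a matrix over $\Lambda_0$ plus a matrix of rank one. So each row has at most one positive and one negative entry. Both matrices have norm $\exp(a_k)$, where
$$a_k=\delta\max(k-w,0). \tag{2.2}$$
The first row is therefore $0$, and the $k$-th row is $(a_k,0,\dots,0,-a_k)$. By [CKO1], the fiber is $S^{2j-1}\times T^{2(n-1-j)}\subset\mathcal F(1,n-1;n)$ with $j=\lfloor w\rfloor$. This family runs from a torus to a Lagrangian sphere.

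**Proposition 2.4.** *Let $\lambda=(n,n,0,\dots,0)$ with $n\ge4$, so that $\mathcal O_\lambda=\mathrm{Gr}(2,n)$. Put $[k]=1+\theta+\dots+\theta^{k-1}$. The Toeplitz patterns in $\Delta_\lambda$ are the arrays with first row $2$ and further rows $(k+d_k,\,k-d_k,\,0,\dots,0)$, where*
$$d_k=\max(0,\,1-\operatorname{val}[k]),\qquad \theta\in\Lambda_0^\times,\quad \operatorname{val}[n]\ge1 .$$
*There is exactly one if $n$ is prime, and there is a continuum if $n$ is composite.*

*Proof.* Suppose that $p$ has top row $\lambda$. Then $p$ has coefficients in $\Lambda_0$, and its reduction vanishes to order two at $z=0$. Up to a unit, $p=(y_1-z)(y_2-z)$ with $\operatorname{val}y_i>0$.

Let $C$ be multiplication by $z$ on $\Lambda_0[z]/(p)\cong\Lambda_0^2$. The matrices $T_k(p)$ and $C^k$ have the same cokernel. Taking $k=n$ gives $\operatorname{val}y_i=1$. Put $\theta=y_2/y_1$ and $v_k=\operatorname{val}[k]$. The entries of $C^k$ have valuations
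$$k-1+v_k,\qquad k+v_{k-1},\qquad k+v_{k+1},\qquad k+1+v_k .$$
Since $[k+1]-\theta[k]=1$, the least of them is $k-1+\min(v_k,1)$. This proves the formula in both directions.

If $n$ is prime, then either $\theta$ reduces to a primitive $n$-th root of unity, or it reduces to $1$ in characteristic $n$. In both cases $d_k=1$ for $0<k<n$. If $r<n$ is a prime factor of $n$, let $\Lambda$ extend $\mathbb Q_r$ and let $\theta$ be a primitive $n$-th root of unity. Then $v_{n/r}$ is a fixed positive multiple of $\operatorname{val}r$, which can be any positive number. $\square$

## 3. Heavy fibers of involutive maps

In this section we fix the Floer-theoretic conventions and prove the excision lemma on which Theorem B depends.

### 3.1. Floer complexes over $\Lambda_0$

Let a compact connected group $G$ act on a closed connected symplectic manifold $(M,\omega)$ with equivariant moment map $\mu$.

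**Definition 3.1.** We say that $M$ is *of Fano type* if it has a $G$-invariant compatible almost complex structure $J_0$ that is tamed by a closed form representing $c_1(M)$.

This class is closed under products. We use almost complex structures from a small contractible invariant neighborhood of $J_0$, and their images under Hamiltonian diffeomorphisms. All non-constant spheres then have positive Chern number. Classical Floer theory [HS, PSS] thus applies, also in families, since bubbling in a moduli space of dimension at most one would leave a main component of negative expected dimension.

The counts are integers, so they may be weighted in any $\Lambda$. No novelty is claimed for this freedom; see [KS] for the dependence of spectral invariants on coefficients.

Fix a homomorphism $q\colon H_2(M;\mathbb Z)\to\Lambda^\times$ with $\operatorname{val}q=\omega$. This includes the choice of a B-field, and it defines the small quantum cohomology $QH(M)$ over $\Lambda$.

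We follow the conventions of [Va, MSV]. For a non-degenerate Hamiltonian $H$, the complex $CF(H)$ is the free $\Lambda_0$-module on the contractible one-periodic orbits. Choose for each orbit $x$ a cap, and a scalar $t_x$ whose valuation is the action. A cylinder $v$ from $x$ to $y$ has weight $t_yt_x^{-1}q(\hat v)$, where $\hat v$ is the capped-off sphere. If $v$ solves the continuation equation of a homotopy $H_s$, the valuation of its weight is
$$E(v)=\int v^*\omega+\int H_{+\infty}(y)\,dt-\int H_{-\infty}(x)\,dt=\iint|\partial_sv|^2+\iint(\partial_sH_s)(v). \tag{3.1}$$

Suppose that $\partial_sH_s\ge0$. Then $E\ge0$, and $E=0$ exactly for the $s$-independent solutions along which $\partial_sH_s=0$. By Gromov compactness, a small perturbation of the data keeps $E\ge0$, and its solutions with $E=0$ lie near the unperturbed ones. This has the following consequences, which also hold for compact families of homotopies.

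- Monotone continuation maps, and the homotopies between them, are defined over $\Lambda_0$.
- Modulo $\Lambda_+$, the differentials vanish.
- Modulo $\Lambda_+$, an entry of a continuation map vanishes if there is no solution with $E=0$. It is non-zero if there is exactly one, and that one is regular of index zero.

For an autonomous $H$, let $HF(H)$ be the direct limit of the cohomologies of $CF(H')$ over non-degenerate $H'<H$. The PSS map gives
$$\varinjlim_{c\to\infty}HF(H+c)=HF(H)\otimes\Lambda=QH(M). \tag{3.2}$$
The products $HF(NH)\otimes HF(N'H)\to HF((N+N')H)$ are compatible with continuation maps and with the quantum product.

It will be convenient to perturb in a separate time interval. Fix $\beta(t)\ge0$ of integral one, supported in $(0,\frac12)$. For a small Hamiltonian $P_t$ supported in $t\in(\frac12,1)$, put
$$H^P=\beta(t)H+P_t .$$
This is non-degenerate for generic $P$. Reparametrizing time does not affect Floer cohomology. So $HF(H)$ is the direct limit of the cohomologies of $CF(H^{P_j}-\varepsilon_j)$, for suitable $P_j\to0$ and constants $\varepsilon_j\to0$. One sequence serves for any finite set of functions $H$.

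### 3.2. Heavy sets

Let $\mathcal L(H)\subset QH(M)$ be the image of $HF(H)$. It increases with $H$, and $\mathcal L(H+c)=t^{-1}\mathcal L(H)$ when $\operatorname{val}t=c$. For a non-zero idempotent $e$, put
$$\rho(H)=\sup\{\operatorname{val}t : e\in t\mathcal L(H)\},\qquad \zeta(H)=\lim_{N\to\infty}\rho(NH)/N .$$
The product gives $\rho\le\zeta$. The functional $\zeta$ is monotone, positively homogeneous and invariant under Hamiltonian diffeomorphisms, and $\zeta(H+c)=\zeta(H)+c$.

A compact set $Y$ is *$e$-heavy* if $\zeta(H)\le\max_YH$ for all $H$. It is *$e$-superheavy* if $\zeta(H)\ge\min_YH$ for all $H$. These are the notions of [EP] in the sign convention of [MSV]. An $e$-heavy set meets every $e$-superheavy set, so a set with both properties is non-displaceable.

### 3.3. Excision

Call a smooth function $A\ge0$ *flat* if it vanishes to infinite order along its zero set. The proof of the next lemma follows Varolgunes' proof of the Mayer-Vietoris property [Va].

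**Lemma 3.2.** *Let $A$ be flat and Poisson commute with $H$ and $H'$. Suppose that for generic small $P$ we have a homotopy commutative square over $\Lambda_0$,*
$$\begin{array}{ccc}CF(H^P)&\longrightarrow&CF((H+A)^P)\\ \downarrow&&\downarrow\\ CF(H'^P)&\longrightarrow&CF((H'+A)^P),\end{array}$$
*compatible with the direct limits, whose horizontal arrows are continuation maps. Call an orbit $x$ inner if $A(x(0))>0$, and outer otherwise. Suppose that, modulo $\Lambda_+$, the vertical arrows preserve the inner and outer subspaces and are isomorphisms on the inner ones. Then the sequence*
$$HF(H)\to HF(H+A)\oplus HF(H')\to HF(H'+A),$$
*whose second map is the difference, is exact in the middle.*

*Proof.* Along each orbit, $A$ is constant for $t\le\frac12$. So the zero-energy solutions for a horizontal arrow are exactly the outer orbits. They are regular of index zero, because flatness makes the linearized equation independent of $s$. Modulo $\Lambda_+$, each horizontal arrow thus kills the inner subspace and is an isomorphism on the outer one.

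The vertical arrows then induce isomorphisms on the horizontal kernels and cokernels. Hence the total complex of the square is acyclic modulo $\Lambda_+$. It is finite and free over a local ring, so it is acyclic. The resulting exact sequence passes to the direct limit. $\square$

The existence of heavy fibers is due to Mak, Sun and Varolgunes [MSV]. We include a proof for our coefficients, in the form that we need.

**Proposition 3.3.** *Let $\Psi\colon M\to\mathbb R^d$ have Poisson commuting components. For each smooth $\varphi$ on $\mathbb R^d$ there is an $e$-heavy fiber $\Psi^{-1}(r)$ with $\zeta(\varphi\circ\Psi)=\varphi(r)$. If only one fiber is $e$-heavy, then it is $e$-superheavy.*

*Proof.* We omit $\circ\,\Psi$ from the notation. First, let $H,A,A'$ be functions of $\Psi$, with $A,A'$ flat and $AA'=0$. We claim that
$$\zeta(H)\ge\min\big(\zeta(H+A),\,\zeta(H+A')\big). \tag{3.3}$$
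Let $c$ be less than the right side. Replace $(H,A,A')$ by $N(H-c,A,A')$ with $N$ large. Then $e$ lifts to classes $a\in HF(H+A)$ and $a'\in HF(H+A')$, and we must show $\zeta(H)\ge0$.

By (3.2), the difference of their images in $HF(H+A+A')$ is killed by some non-zero $t\in\Lambda_0$. By bilinearity of the product, $ta^m$ and $ta'^m$ have the same image for every $m$. Lemma 3.2 applies to the continuation square of $mH,mA,mA'$, because $A'$ vanishes at the initial point of each inner orbit. It gives $te\in\mathcal L(mH)$ for all $m$, which proves (3.3).

Now put $c=\zeta(\varphi)$. Call a compact box $I\subset\mathbb R^d$ *good* if $\zeta(\psi)\le c$ whenever $\psi<\varphi$ on $I$. A box containing $\Psi(M)$ is good.

Cut a good box $I$ into closed halves $I_\pm$ by a coordinate hyperplane, and suppose that neither half is good. Choose $\psi_\pm<\varphi$ on $I_\pm$ with $\zeta(\psi_\pm)>c$. Let $D\ge0$ vanish exactly on $I$. Let $A_\pm$ be flat and vanish exactly on the closed half-space containing $I_\pm$. For $\varepsilon$ small and $C$ large, the function $\psi=\varphi-\varepsilon+CD$ satisfies $\psi+CA_\pm\ge\psi_\pm$ on $\Psi(M)$. Then (3.3) gives $\zeta(\psi)>c$, a contradiction.

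So there are nested good boxes shrinking to a point $r$. It follows that $r\in\Psi(M)$, and that
$$\zeta(\psi)\le\psi(r)+c-\varphi(r)\qquad\text{for all }\psi.$$
Homogeneity gives $\zeta(\psi)\le\psi(r)$, so the fiber over $r$ is heavy and $c\le\varphi(r)$. Taking $\psi=0$ gives $c\ge\varphi(r)$.

For the last statement, let $Y=\Psi^{-1}(r)$ be the only heavy fiber. Any $H$ is bounded below by some $\varphi$ with $\varphi(r)\ge\min_YH-\varepsilon$, and then $\zeta(H)\ge\zeta(\varphi)=\varphi(r)$. $\square$

## 4. Bott-Samelson cycles and moment maps

In this section we prove Theorem B. Identify $\mathfrak g^*$ with $\mathfrak g$ by an invariant inner product, and fix a maximal torus and positive roots. A function on $M$ is *radial* if it is a smooth invariant function of $\mu$. Radial functions commute with every function of $\mu$.

### 4.1. Seidel classes of families

Let $\gamma\colon B\to\Omega G$ be a smooth family of based loops. Our parameter spaces $B$ are iterated bundles of flag manifolds. Their homology is free, even, and spanned by smooth oriented cycles.

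Each loop $\gamma_b$ defines a Hamiltonian fibration over $S^2$. Counting holomorphic sections as $b$ runs over a cycle $\sigma$ gives a class $S(\sigma)\in QH^{\mathrm{ev}}(M)$; see [Se, Sa, GMP]. Together these classes form
$$S(\gamma)\in H^*(B)\otimes QH^{\mathrm{ev}}(M).$$
Sections are weighted compatibly with $q$, and the valuation of a weight is the coupling class determined by $\mu$. This fixes $S(\gamma)$ up to a factor in $\Lambda_0^\times$, which we ignore.

The class $S(\gamma)$ is natural in $B$ and satisfies $S(\gamma\gamma')=S(\gamma)S(\gamma')$. This is Savelyev's product formula [Sa]. It is stated there for monotone manifolds, where monotonicity serves only to control bubbling, as Fano type does here. Applying it to $G\times G$ and using the Künneth formula shows that $S(\gamma)$ is also multiplicative for products of $G$-manifolds.

We recall the description on Floer complexes. Let the loops equal $1$ outside $(0,\frac12)$, and let $F_b=\langle\mu,\dot\gamma_b\gamma_b^{-1}\rangle$ be their Hamiltonians. Let $H$ and $h$ be radial, with $F_b\le\beta h$ for all $b$.

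The map $x\mapsto\gamma_bx$ identifies the Floer data of $H^P$ with Floer data for $H^P+F_b$. Caps can be chosen continuously in $b$, since $\pi_2(G)=0$. The action of $\gamma_bx$ does not depend on $b$. Indeed, its variation is $\int\langle\mu(x(t)),\partial_t(\gamma_b^{-1}\delta\gamma_b)\rangle dt$, and $\mu(x(t))$ is constant for $t\le\frac12$.

Let $\kappa(s)$ increase from $0$ to $1$. Count pairs $(b,v)$, where $b$ lies on $\sigma$ and $v$ is a solution from $\gamma_bx$ to $y$ for the monotone homotopy
$$H_{s,b}=H^P+F_b+\kappa(s)(\beta h-F_b).$$
This gives a chain map over $\Lambda_0$,
$$S_\sigma\colon CF(H^P)\to CF((H+h)^P).$$
It commutes with monotone continuation maps up to homotopy over $\Lambda_0$. By the gluing argument of [Se], it becomes multiplication by $S(\sigma)$ under (3.2). In particular
$$S(\sigma)\,\mathcal L(H)\subset\mathcal L(H+h). \tag{4.1}$$

### 4.2. Broken geodesics

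Let $\nu$ be a dominant cocharacter, so that $\exp\nu=1$, and let $G_\nu$ be its centralizer. Let $\tau_1<\dots<\tau_r$ be the times in $(0,1)$ at which the connected centralizer $G_i$ of $\exp(\tau_i\nu)$ is larger than $G_\nu$. Put $\tau_0=0$ and $\tau_{r+1}=1$. The cycle of Bott and Samelson [BS] is
$$B_\nu=G\times_{G_\nu}G_1\times_{G_\nu}\cdots\times_{G_\nu}G_r/G_\nu .$$
To $b=[g_0,\dots,g_r]$ we attach the velocities $\nu_i=\mathrm{Ad}(g_0\cdots g_i)\nu$, and the loop equal to $\exp(\tau\nu_i)$ on $[\tau_i,\tau_{i+1}]$.

The velocities embed $B_\nu$ in $(\mathcal O_\nu)^{r+1}$, and the image contains the diagonal. A root with $\alpha(\nu)>0$ occurs in $G/G_\nu$ and in exactly $\alpha(\nu)-1$ of the spaces $G_i/G_\nu$. Hence
$$\dim B_\nu=2\sum_{\alpha>0}\alpha(\nu). \tag{4.2}$$
We reparametrize by $\tau=\int_0^t\beta$, with $\beta$ vanishing near the breaks, and put $s_\nu=S([B_\nu])$. These cycles were used for co-adjoint orbits in [Ch1].

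Since all velocities lie in $\mathcal O_\nu$, we have $F_b\le\beta h_\nu$, where
$$h_\nu(m)=\max_{\nu'\in\mathcal O_\nu}\langle\mu(m),\nu'\rangle .$$
If $\mu(m)$ is conjugate to the dominant element $\xi$, then $h_\nu(m)=\langle\xi,\nu\rangle$.

Let $U_\nu\subset M$ be the open set on which $G_\xi\subset G_\nu$. There the maximum is attained at a single point $\pi(m)\in\mathcal O_\nu$. It is non-degenerate, because the Hessian on the root space of $\alpha$ is proportional to $-\alpha(\xi)\alpha(\nu)$. So $h_\nu$ is smooth on $U_\nu$, and it generates the circle action
$$\psi_\tau(m)=\exp(\tau\pi(m))\,m .$$

The next proposition is the main step. It says that, on $U_\nu$, the family $B_\nu$ behaves like the single loop $\psi$, although $\psi$ need not extend to $M$. The use of constant solutions at a maximum goes back to [MT, Sa], and the second variation argument follows [AS].

**Proposition 4.1.** *Let $H$ and $h\ge h_\nu$ be radial. Suppose that $h=h_\nu$ on an invariant open set $U\subset U_\nu$. Modulo $\Lambda_+$, the map $S_{[B_\nu]}$ has no entries between orbits with different initial points, and it is an isomorphism on the span of the orbits starting in $U$.*

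*Proof.* By (3.1), a pair $(b,v)$ of energy zero satisfies $v(s,t)=\gamma_b(t)x(t)=y(t)$, and $F_b=\beta h$ along $y$. In particular $x(0)=y(0)$.

Since $\psi_1$ is the identity, the orbits of $H^P$ and of $(H+h)^P$ starting in $U$ have the same initial points. Let $x$ and $y$ be such orbits, starting at $m$. For $t\le\frac12$ the value of $\mu$ along them is constant. So $F_b=\beta h$ along $y$ exactly when all velocities of $b$ equal $\pi(m)$. This determines $b$, and then $y=\gamma_bx$. Hamiltonian loops preserve contractibility of orbits. Thus there is exactly one zero-energy pair from $x$ to $y$, and it remains to show that it is regular of index zero.

*The kernel is zero.* Consider all pairs $(b,v)$ near the given one with asymptotes $\gamma_bx$ and $y$, whether or not they solve the equation. The quantity
$$E=\iint\omega\big(\partial_sv,\ \partial_tv-X_{H_{s,b}}\big)+\iint\kappa'(s)\,(\beta h-F_b)(v)$$
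is constant on them. Let $(\delta b,\eta)$ be in the kernel of the linearized equation, and expand $E$ to second order in this direction.

Both arguments of $\omega$ vanish at our solution, so the first integral contributes $\iint|\partial_s\eta|^2$. The second integrand is non-negative and vanishes at our solution, so its contribution is non-negative. Both contributions are therefore zero.

Since $\eta\to0$ as $s\to+\infty$, we get $\eta=0$. The second contribution is then a positive definite form in the variations of the velocities, because the maximum at $\pi(m)$ is non-degenerate. Hence $\delta b=0$.

*The index is zero.* The index equals $\dim B_\nu+\operatorname{ind}D$, where $D$ is the linearized operator for fixed $b$. The linearized flows at its two ends differ by the loop $d\vartheta_\tau(m)$, where $\vartheta_\tau=\exp(-\tau\pi(m))\circ\psi_\tau$.

The map $\pi\colon U_\nu\to\mathcal O_\nu$ is an equivariant submersion. The circle action $\vartheta$ fixes the fiber of $\pi$ through $m$ pointwise, and it covers the rotation of $\mathcal O_\nu$ by $\exp(-\tau\pi(m))$. So its non-zero weights at $m$ are, up to sign, the positive numbers $\alpha(\nu)$. They all have the same sign, because its Hamiltonian $h_\nu-\langle\mu,\pi(m)\rangle$ has a minimum at $m$.

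It follows that $\operatorname{ind}D=\pm2\sum_{\alpha>0}\alpha(\nu)$. The sign is negative because $D$ is injective. By (4.2), the total index is zero. $\square$

### 4.3. The position of the heavy level

From now on, $e$ is a primitive idempotent of $QH^{\mathrm{ev}}(M)$, and $\chi\colon QH^{\mathrm{ev}}(M)\to\Lambda$ is the character with $\chi(e)=1$.

**Theorem 4.2.** *There is exactly one dominant $\xi$ for which $\mu^{-1}(\mathcal O_\xi)$ is $e$-heavy, and this set is $e$-superheavy. For every dominant cocharacter $\nu$,*
$$\log|\chi(S(\sigma))|\le\langle\xi,\nu\rangle\quad\text{for all }\sigma\in H_*(B_\nu;\mathbb Z), \tag{4.3}$$
$$\log|\chi(s_\nu)|=\langle\xi,\nu\rangle\quad\text{if }G_\xi\subset G_\nu . \tag{4.4}$$
*Moreover, $\xi$ is the shortest vector with $\langle\xi,\nu\rangle\ge\log|\chi(s_\nu)|$ for all such $\nu$.*

*Proof.* Apply Proposition 3.3 to generating invariant polynomials of $\mu$. It gives an $e$-heavy set $\Sigma=\mu^{-1}(\mathcal O_\xi)$. We prove (4.3) and (4.4) for any such $\xi$.

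Let $\mathcal L_\Sigma$ be the union of the $\mathcal L(H)$ over all $H$ that are negative on $\Sigma$. Radial functions are cofinal among these. Define an ultrametric seminorm on $QH(M)$ by
$$\|a\|_\Sigma=\inf\{|t|:a\in t\mathcal L_\Sigma\}.$$
Heaviness gives $\rho(H)\le\zeta(H)\le0$ for all these $H$. Hence $\|e\|_\Sigma\ge1$.

Apply (4.1) with radial functions $h\ge h_\nu$ tending uniformly to $h_\nu$. Since $h_\nu=\langle\xi,\nu\rangle$ on $\Sigma$, we obtain
$$\|S(\sigma)a\|_\Sigma\le\exp\langle\xi,\nu\rangle\cdot\|a\|_\Sigma . \tag{4.5}$$

We claim that equality holds for $s_\nu$ when $G_\xi\subset G_\nu$. In this case $\Sigma\subset U_\nu$. Choose a radial $h\ge h_\nu$ that equals $h_\nu$ on an invariant neighborhood $U\subset U_\nu$ of $\Sigma$. It suffices to prove that
$$s_\nu a\in\mathcal L(H+h)\ \text{ and }\ H|_\Sigma<0\quad\Longrightarrow\quad a\in\mathcal L_\Sigma .$$

Choose a small $\varepsilon>0$ and a flat radial function $0\le\varphi\le1$, equal to $1$ on $\Sigma$ and supported in $U\cap\{H<-\varepsilon\}$. Put
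$$H_c=c(1-\varphi)-\varepsilon,\qquad A=c\varphi ,$$
so that $H_c+A$ is the constant $c-\varepsilon$. For large $c$ we have $H\le H_c$, so $s_\nu a$ lifts to $HF(H_c+h)$. By (3.2), for large $c$ the class $a$ lifts to $HF(c-\varepsilon)$.

Map the first lift by continuation, and the second by $S_{[B_\nu]}$, to $HF(c-\varepsilon+h)$. The two images agree in $QH(M)$. By (3.2), they agree in $HF(c-\varepsilon+h)$ after $c$ is increased. By Proposition 4.1, Lemma 3.2 applies to $H_c$, $H_c+h$ and $A$, with vertical maps $S_{[B_\nu]}$. Hence $a\in\mathcal L(H_c)\subset\mathcal L_\Sigma$, which proves the claim.

The quotient of $e\,QH^{\mathrm{ev}}(M)$ by its vectors of seminorm zero is a non-zero normed space. By (4.5), each $S(\sigma)$ acts on it, and its only eigenvalue is $\chi(S(\sigma))$. Evaluating on an eigenvector gives (4.3) and (4.4).

The dominant $\nu$ with $G_\xi\subset G_\nu$ form a rational cone containing $\xi$. So $\xi$ is a non-negative combination of cocharacters satisfying (4.4). If $\xi'$ satisfies all the inequalities of the theorem, it follows that $\langle\xi',\xi\rangle\ge\langle\xi,\xi\rangle$. Thus $\xi$ is their unique shortest solution. In particular $\chi$ determines $\xi$, and Proposition 3.3 shows that $\Sigma$ is superheavy. $\square$

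### 4.4. The unitary group

Let $G=U(n)$ and $\varpi_j=\operatorname{diag}(1^j,0^{n-j})$. Then $B_{\varpi_j}=\mathrm{Gr}(j,n)$. The loop attached to a subspace rotates it once and fixes its orthogonal complement. Call this family $\gamma^j$, let $z$ be the hyperplane class of $\mathbb P^{n-1}$, and put
$$f_\chi=\sum_if_iz^i=\chi(S(\gamma^1))\in H^*(\mathbb P^{n-1};\Lambda)=\Lambda[z]/(z^n).$$
We also write $\Delta_j=\det(f_{n-1-a-b})_{0\le a,b<j}$.

**Theorem 4.3.** *The element $f_\chi$ is invertible. The only $e$-heavy fiber of $\Phi\circ\mu$ lies over $\mathbf u(f_\chi^{-1})$, and it is $e$-superheavy. If $\xi$ is the top row of this pattern, then $\log|\Delta_j|=\xi_1+\dots+\xi_j$ whenever $\xi_j>\xi_{j+1}$ or $j=n$.*

*Proof.* Pulled back to the full flag manifold, $\gamma^j$ is the product of the rotations of $j$ orthogonal lines. Hence
$$\chi(S(\gamma^j))=f_\chi(z_1)\cdots f_\chi(z_j),$$
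where the $z_i$ are the Chern roots of the dual tautological bundle. For $j=n$ this is $f_0^n$, which is non-zero by (4.4).

Multiplication by the Vandermonde determinant identifies $H^*(\mathrm{Gr}(j,n);\Lambda_0)$ with $\wedge^j(\Lambda_0[z]/(z^n))$. It takes Schubert classes to wedges of monomials, and it takes multiplication by $\prod f_\chi(z_i)$ to $\wedge^jT_n(f_\chi)$. The norm of a cohomology class equals the norm of its multiplication operator. Therefore
$$\max_\sigma|\chi(S(\sigma))|=\|\wedge^jT_n(f_\chi)\|,\qquad |\chi(s_{\varpi_j})|=|\Delta_j| .$$

Let $\xi$ be given by Theorem 4.2, and let $\eta$ be the top row of $\mathbf u(f_\chi^{-1})$. By (2.1) and (4.3),
$$\eta_1+\dots+\eta_j\le\xi_1+\dots+\xi_j .$$
By (4.4), equality holds for $j=n$ and whenever $\xi_j>\xi_{j+1}$. Between such indices the right side is linear in $j$, while the left side is concave. So $\eta=\xi$.

The subgroup $U(k)$ has moment map $\mu^{(k)}$, and its family of loops is the restriction of $\gamma^1$ to $\mathbb P^{k-1}$. Its polynomial is thus $f_\chi$ modulo $z^k$, and its heavy level is the $k$-th row of $\mathbf u(f_\chi^{-1})$. A compact set containing a heavy set is heavy, so no other fiber of $\Phi\circ\mu$ can be heavy. Now apply Proposition 3.3 to the functions $\operatorname{tr}\big((\mu^{(k)})^j\big)$. $\square$

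## 5. Classification of heavy fibers

We now compute $f_\chi$ for co-adjoint orbits and deduce Theorem A. For $x\in\mathcal O_\lambda$, let $V_1\subset V_2\subset\cdots$ be the sums of its top eigenspaces. We take the sign convention in which these are holomorphic subbundles. The other convention differs by complex conjugation, which preserves $\Phi$.

The following is a special case of Chow's computation [Ch2].

**Proposition 5.1.** *Let $M=\mathcal O_\lambda$, and let $m$ be the rank of $\mathbb C^n/V_1$. Then*
$$S(\gamma^1)=t\sum_{i=0}^m c_{m-i}(\mathbb C^n/V_1)\,z^i,\qquad \operatorname{val}t=-\lambda_1 .$$

*Proof.* The Hamiltonian rotating a line $\ell$ has maximum $\lambda_1$, attained where $\ell\subset V_1$. By (3.1), the constant sections through these points have the least area, and their weight has valuation $-\lambda_1$. The fibration of the loop is therefore the flag bundle of
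$$\mathcal E=\big(\ell\otimes\mathcal O(1)\big)\oplus\big(\ell^\perp\otimes\mathcal O\big)\longrightarrow\mathbb P^1 .$$
Its vertical tangent bundle is a quotient of the pullback of $\operatorname{End}\mathcal E$, whose summands have degree at least $-1$. So all stable sections are unobstructed. A component of their moduli space can contribute only if evaluation at $\infty$, as a map to $\mathbb P^{n-1}\times\mathcal O_\lambda$, is generically finite on it.

Two connected groups preserve the fibers of this map. One consists of the shears given by maps $\ell^\perp\otimes\mathcal O\to\ell\otimes\mathcal O(1)$ vanishing at $\infty$. The other consists of the translations of $\mathbb P^1$, lifted so as to fix the fiber over $\infty$. An isolated point of a fiber is fixed by both groups.

Invariance under shears forces each subbundle $V_i$ to contain $\ell\otimes\mathcal O(1)$. Invariance under translations forces the quotients to be constant. So only the constant sections above contribute. They sweep out $\{\ell\subset V_1\}$ once. This locus is dual to the Euler class of $\operatorname{Hom}(\ell,\mathbb C^n/V_1)$, which is the stated sum. $\square$

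Together with Theorem 4.3, this gives Theorem A(2).

**Corollary 5.2.** *The only $e$-heavy Gelfand-Cetlin fiber of $\mathcal O_\lambda$ is $L(\mathbf u(p))$, where*
$$p^{-1}=t\sum_i\chi\big(c_{m-i}(\mathbb C^n/V_1)\big)z^i,\qquad\operatorname{val}t=-\lambda_1 .$$
*This fiber is $e$-superheavy.*

Not every Toeplitz pattern need arise from $QH(\mathcal O_\lambda)$. We realize all of them on products of projective spaces, and then transfer the rigidity along the moment map. The transfer is analogous to the reduction arguments of [AM, Bo].

**Theorem 5.3.** *For every Toeplitz pattern $\mathbf u=\mathbf u(p)$, the fiber $L(\mathbf u)$ is stably non-displaceable in its co-adjoint orbit $\mathcal O_\lambda$. That is, $L(\mathbf u)\times S^1$ is non-displaceable in $\mathcal O_\lambda\times T^*S^1$.*

*Proof.* Let $y\in\Lambda^\times$ have positive valuation. Consider $\mathbb P^{n-1}=\mathcal O_{(n\operatorname{val}y,0,\dots,0)}$, with $q(\text{line})=y^n$. Its quantum cohomology has a character sending the hyperplane class to $y$. Proposition 5.1 gives
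$$f_\chi=t\sum_iy^{n-1-i}z^i=\frac{ty^n}{y-z},\qquad ty^n\in\Lambda_0^\times .$$
For the one-point orbit $\{cI\}$, the element $f_\chi^{-1}$ is a scalar of valuation $c$.

Represent $p$ by a polynomial and factor it as
$$p=t_0\prod_i(y_i-z)\prod_j(1-z/y_j'),\qquad \operatorname{val}y_i>0\ge\operatorname{val}y'_j .$$
The last product is a unit of $\Lambda_0[z]/(z^n)$, so we may discard it. Let $N$ be the product of the point $\{(\operatorname{val}t_0)I\}$ and the projective spaces attached to the $y_i$, with the diagonal action and moment map $\mu$. The product character has $f_\chi^{-1}=p$. By Theorem 4.3, the set $\mu^{-1}(L(\mathbf u))\subset N$ is heavy and superheavy. It is therefore non-displaceable.

Suppose that a Hamiltonian $K_t$ on $\mathcal O_\lambda$ displaces $L(\mathbf u)$. Extend it to a compactly supported function on $\mathcal H_n$. The map $\mu$ is Poisson and $\mathcal O_\lambda$ is a symplectic leaf, so the flow of $K_t\circ\mu$ covers the flow of $K_t$. It thus displaces $\mu^{-1}(L(\mathbf u))$, a contradiction.

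A stable displacement would displace $L(\mathbf u)\times(\text{equator})$ in $\mathcal O_\lambda\times S^2$, for a sphere of large area. Repeat the argument on $N\times S^2$, adding the height function to the commuting family. By Theorem 4.2 for the rotation action, exactly one level of the height is heavy. By Hamiltonian invariance, it is the equator. This gives the same contradiction. $\square$

**Theorem 5.4.** *Let $\lambda_1>\dots>\lambda_n$. Every Toeplitz pattern in $\Delta_\lambda$ is the position of the $e$-heavy fiber of $\mathcal O_\lambda$, for some $\Lambda$, $q$ and $e$.*

*Proof.* We use the following presentation [GK, CF]. Let $x_j=c_1(V_j/V_{j-1})$, and let $q_j$ be the weight of the Schubert line of area $\lambda_j-\lambda_{j+1}$. Define
$$D_{n+1}=1,\qquad D_n=z+x_n,\qquad D_j=(z+x_j)D_{j+1}+q_jD_{j+2}.$$
Then $QH(\mathcal O_\lambda)$ is generated by the $x_j$, subject to $D_1=z^n$. In this ring, $D_2=\sum_i c_{n-1-i}(\mathbb C^n/V_1)z^i$.

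By the preceding proof, the given pattern is $\mathbf u(f^{-1})$, where $f$ comes from a character of $QH(N)$. Since $\lambda$ has distinct entries, Theorem 4.3 gives $\log|\Delta_j|=\lambda_1+\dots+\lambda_j$ for every $j$.

Regard $f$ as a polynomial of degree $n-1$. The $\Delta_j$ are the Hankel determinants of the expansion of $f/z^n$ at infinity. As they are non-zero, we have Jacobi's continued fraction [Wa]
$$\frac{f}{z^n}=\cfrac{\Delta_1}{z+x_1+\cfrac{q_1}{z+x_2+\cdots+\cfrac{q_{n-1}}{z+x_n}}}\ ,\qquad q_j=-\frac{\Delta_{j-1}\Delta_{j+1}}{\Delta_j^2},$$
with $x_j\in\Lambda$ and $\Delta_0=1$. Here $\operatorname{val}q_j=\lambda_j-\lambda_{j+1}$, so the $q_j$ are admissible weights.

The right side equals $\Delta_1D_2/D_1$, and the left side is in lowest terms. Hence $D_1=z^n$ and $f=\Delta_1D_2$. The scalars $x_j$ thus define a character of $QH(\mathcal O_\lambda)$, and Corollary 5.2 completes the proof. $\square$

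## 6. Displacement of fibers

We give two displacement criteria and deduce Theorem C. The first is the standard observation used in [Pa].

**Lemma 6.1.** *If $L(\mathbf u)$ is non-displaceable, then the $k$-th row of $\mathbf u$ has sum $\frac kn\sum_i\lambda_i$.*

*Proof.* The row sums determine the diagonal of every $x\in L(\mathbf u)$. If two diagonal entries differ, conjugation by a permutation matrix displaces the fiber. $\square$

The second is a version of McDuff's probes [Mc] that also works on the singular faces of $\Delta_\lambda$. For $k<n$, the *upper neighbors* of $u^{(k)}_i$ are $u^{(k+1)}_i$ and $u^{(k-1)}_{i-1}$. Its *lower neighbors* are $u^{(k+1)}_{i+1}$ and $u^{(k-1)}_i$. Undefined entries are omitted.

**Lemma 6.2.** *Let $a$ be the largest lower neighbor of $u^{(k)}_i$, and let $b$ be its smallest upper neighbor. Suppose that $u^{(k)}_i$ is strictly closer to one end of $[a,b]$ than to the other, and that only one neighbor equals the closer end. Then $L(\mathbf u)$ is displaceable.*

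*Proof.* Replacing $x$ by $-x$, we may assume that the closer end is $b$. Let $Z$ consist of the matrices whose pattern agrees with $\mathbf u$, except that the chosen entry is any $y\in(a,b]$.

Let $Q_j$ be the characteristic polynomial of $x^{(j)}$. On $Z$, the number $y$ is a simple root of $Q_k$, and $b$ is a simple root of $Q_{k-1}Q_{k+1}$. So both extend to smooth eigenvalue functions near $Z$ in $\mathcal H_n$.

Let $\Pi$ be the spectral projector of $x^{(k)}$ for $y$. Let $W$ be the last coordinate of the vector $\Pi\,(x_{1,k+1},\dots,x_{k,k+1})^T$. Expansion of the bordered determinants gives
$$|W|^2=-\frac{Q_{k-1}(y)\,Q_{k+1}(y)}{Q_k'(y)^2}=(b-y)\,g ,$$
where $g$ is smooth and positive near $Z$.

An invariant function of $x^{(j)}$ generates conjugation by elements of $U(j)$ commuting with $x^{(j)}$. This preserves $W$ if $j\ne k$. The flows of the coefficients of $Q_k(z)/(z-y)$ also preserve $W$, since they act trivially on the image of $\Pi$. The flow of $y$ multiplies $W$ by $\exp(\pm2\pi\sqrt{-1}\,t)$. All these flows preserve $g$.

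Put $w=W/\sqrt{\pi g}$, so that $\pi|w|^2=b-y$. Taking the bracket of this identity with $w$ gives $\{\operatorname{Re}w,\operatorname{Im}w\}=\pm1$ where $w\neq0$, and hence everywhere near $Z$ by density.

The function $w$ maps $Z$ properly to the open disc of area $b-a$. If $K_t$ is compactly supported in this disc, the flow of $K_t\circ w$ therefore preserves $Z$ and covers the flow of $\pm K_t$. The image of $L(\mathbf u)$ lies on a circle enclosing less than half of the area, which can be displaced within the disc. Cutting off $K_t\circ w$ away from $Z$ finishes the proof. $\square$

**Theorem 6.3.** *In the following cases, the non-displaceable fibers are exactly those over Toeplitz patterns.*

1. *Let $\lambda=(\lambda_1,0,\dots,0,\lambda_n)$ with $\lambda_1>0>\lambda_n$ and $n\ge3$. If $\lambda_1+\lambda_n\neq0$, there is one such fiber. Otherwise they are the fibers of Example 2.3, with $1\le w\le n-1$ and $\delta=\lambda_1/(n-w)$.*
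2. *Let $\lambda=(n,n,0,\dots,0)$ with $4\le n\le6$. In the notation of Proposition 2.4, the sequence $(d_2,\dots,d_{n-2})$ is $(d)$ for $n=4$, is $(1,1)$ for $n=5$, and is $(d,1,d)$ or $(1,d,1)$ for $n=6$. Here $d\in[0,1]$ is arbitrary.*

Up to translating and rescaling $\lambda$, these are all the orbits in Theorem C.

*Proof.* By Theorem 5.3, it suffices to show that the listed patterns are Toeplitz and that every non-displaceable $L(\mathbf u)$ is on the list.

(1) We may assume that $c=(\lambda_1+\lambda_n)/n\ge0$. For $k\ge2$, interlacing shows that the $k$-th row is $(a_k,0,\dots,0,-b_k)$. Put $a_1=c$ and $b_1=0$. Lemma 6.1 gives $a_k-b_k=kc$.

Let $2\le k\le n-1$. The last entry of row $k$ ranges over $[-b_{k+1},-b_{k-1}]$ and has only one lower neighbor. Lemma 6.2 gives $2b_k\le b_{k-1}+b_{k+1}$, so both sequences are convex. The first entry ranges over $[a_{k-1},a_{k+1}]$, and its lower neighbors are $a_{k-1}$ and $0$. Lemma 6.2 and convexity give
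$$2a_k=a_{k-1}+a_{k+1}\qquad\text{whenever }a_{k-1}>0 .$$

If $c>0$, then $(a_k)$ is an arithmetic progression, which leaves one candidate. It must be the Toeplitz pattern supplied by Corollary 5.2. If $c=0$, then $(a_k)$ is convex, starts at zero, and is arithmetic from its first positive term onward. So it has the form (2.2).

(2) By Lemma 6.1 and interlacing, the rows are $(k+d_k,k-d_k,0,\dots,0)$ with $d_k\ge0$ and $d_1=d_{n-1}=1$. For $2\le k\le n-2$, the first entry has the single upper neighbor $k+1+d_{k+1}$. Its lower neighbors are $k-1+d_{k-1}$ and $k+1-d_{k+1}$.

Lemma 6.2 at the upper end gives
$$2d_k\le\max(d_{k-1}+d_{k+1},\,2).$$
By the maximum principle, all $d_k\le1$. Lemma 6.2 at the lower end then gives $d_k=1$ whenever $d_{k-1}+d_{k+1}<2$.

Write $x=RR^*$, where $R$ is an $n\times2$ matrix with $R^*R=nI$. The $2\times2$ Gram matrices formed from the first $k$ rows and from the last $n-k$ rows of $R$ add up to $nI$. Hence the permutation reversing the coordinates takes the fiber $(d_k)$ to the fiber $(d_{n-k})$. So $d_k=d_{n-k}$.

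These conditions leave only the listed patterns. They are realized in Proposition 2.4 by a primitive $n$-th root of unity $\theta$. The complex Novikov field gives all $d_k=1$. The prime $r=2$ gives $(d)$ and $(1,d,1)$, and the prime $r=3$ gives $(d,1,d)$. $\square$

## References

- [AM] M. Abreu, L. Macarini, *Remarks on Lagrangian intersections in toric manifolds*, Trans. Amer. Math. Soc. 365 (2013).
- [AS] A. Abbondandolo, M. Schwarz, *On the Floer homology of cotangent bundles*, Comm. Pure Appl. Math. 59 (2006).
- [Bo] M. S. Borman, *Quasi-states, quasi-morphisms, and the moment map*, Int. Math. Res. Not. (2013).
- [BS] R. Bott, H. Samelson, *Applications of the theory of Morse to symmetric spaces*, Amer. J. Math. 80 (1958).
- [CF] I. Ciocan-Fontanine, *Quantum cohomology of flag varieties*, Int. Math. Res. Not. (1995).
- [Ch1] C. H. Chow, *Quantum characteristic classes, moment correspondences and the Hamiltonian groups of coadjoint orbits*, arXiv:2107.08576.
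- [Ch2] C. H. Chow, *Peterson-Lam-Shimozono's theorem is an affine analogue of quantum Chevalley formula*, arXiv preprint (2021).
- [CKO1] Y. Cho, Y. Kim, Y.-G. Oh, *Lagrangian fibers of Gelfand-Cetlin systems*, arXiv:1911.04132.
- [CKO2] Y. Cho, Y. Kim, Y.-G. Oh, *A critical point analysis of Landau-Ginzburg potentials with bulk in Gelfand-Cetlin systems*, arXiv:1911.04302.
- [EL] J. D. Evans, Y. Lekili, *Generating the Fukaya categories of Hamiltonian $G$-manifolds*, J. Amer. Math. Soc. 32 (2019).
- [EP] M. Entov, L. Polterovich, *Rigid subsets of symplectic manifolds*, Compos. Math. 145 (2009).
- [GK] A. Givental, B. Kim, *Quantum cohomology of flag manifolds and Toda lattices*, Comm. Math. Phys. 168 (1995).
- [GMP] E. González, C. Y. Mak, D. Pomerleano, *Affine nil-Hecke algebras and quantum cohomology*, arXiv:2202.05785.
- [GS] V. Guillemin, S. Sternberg, *The Gelfand-Cetlin system and quantization of the complex flag manifolds*, J. Funct. Anal. 52 (1983).
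- [HS] H. Hofer, D. Salamon, *Floer homology and Novikov rings*, The Floer Memorial Volume, Birkhäuser, 1995.
- [Ki] Y. Kim, *On non-displaceable Lagrangian submanifolds in two-step flag varieties*, arXiv:2308.01636.
- [Ko] B. Kostant, *Flag manifold quantum cohomology, the Toda lattice, and the representation with highest weight $\rho$*, Selecta Math. 2 (1996).
- [KS] Y. Kawamoto, E. Shelukhin, *Spectral invariants over the integers*, arXiv:2310.19033.
- [Mc] D. McDuff, *Displacing Lagrangian toric fibers via probes*, Proc. Sympos. Pure Math. 82 (2011).
- [MSV] C. Y. Mak, Y. Sun, U. Varolgunes, *A characterization of heaviness in terms of relative symplectic cohomology*, arXiv:2301.12625.
- [MT] D. McDuff, S. Tolman, *Topological properties of Hamiltonian circle actions*, Int. Math. Res. Pap. (2006).
- [NNU] T. Nishinou, Y. Nohara, K. Ueda, *Toric degenerations of Gelfand-Cetlin systems and potential functions*, Adv. Math. 224 (2010).
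- [NU] Y. Nohara, K. Ueda, *Floer cohomologies of non-torus fibers of the Gelfand-Cetlin system*, arXiv:1409.4049.
- [Pa] M. Pabiniak, *Displacing (Lagrangian) submanifolds in the manifolds of full flags*, Adv. Geom. 15 (2015).
- [PSS] S. Piunikhin, D. Salamon, M. Schwarz, *Symplectic Floer-Donaldson theory and quantum cohomology*, Contact and Symplectic Geometry, Cambridge Univ. Press, 1996.
- [Ri] K. Rietsch, *Tropical Toeplitz matrices and parametrisations*, arXiv:2509.06944.
- [Sa] Y. Savelyev, *Quantum characteristic classes and the Hofer metric*, Geom. Topol. 12 (2008).
- [Se] P. Seidel, *$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings*, Geom. Funct. Anal. 7 (1997).
- [Te] C. Teleman, *Gauge theory and mirror symmetry*, Proc. ICM Seoul, 2014.
- [Va] U. Varolgunes, *Mayer-Vietoris property for relative symplectic cohomology*, Geom. Topol. 25 (2021).
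- [Wa] H. S. Wall, *Analytic Theory of Continued Fractions*, Van Nostrand, 1948.
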